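\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\B}{\mathcal B}
\newcommand{\inte}{^{\rm int}}
\newenvironment{proof}{\noindent\textbf{Proof} }{\hfill$\Box$\medskip}

\title{Inverse Boundary Spectral Problem with Infinitely Many Missing Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small We study Gel'fand's inverse problem when an infinite part of the
spectral data is unavailable. We show that a compact Riemannian manifold is
determined by the eigenvalues and the traces of the eigenfunctions on any open
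subset of its boundary or interior, given only for a set of indices of upper
density one. No geometric condition is imposed, and the normalization of the
eigenfunctions may be wrong by a factor $\exp(o(\sqrt\la))$.}

\section{Introduction}

Gel'fand's inverse problem asks whether a compact Riemannian manifold is
determined by the eigenvalues of its Laplacian and the boundary values of the
normalized eigenfunctions. If all these data are available, the answer is
affirmative. It follows from the boundary control method \cite{Bel},
\cite{BK} and Tataru's unique continuation theorem \cite{Tat}; see the
monograph \cite{KKL}. The theory covers measurements on a part of the boundary
\cite{KK}, and also multicomponent media, which Kirpichnikova and Kurylev
\cite{KiK} treated as Riemannian polyhedra. According to the recent preprint
\cite{OA}, in dimensions $n\ge3$ the local Dirichlet-to-Neumann map at zero
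frequency is already sufficient. That map, however, involves every
eigenfunction.

The situation is different when some of the eigenfunctions are not observed.
Isozaki \cite{Iso} showed that finitely many of them can be omitted when one
recovers a potential in a Euclidean domain; see \cite{CS} for asymptotic data.
Katchalov and Kurylev \cite{KK} obtained the corresponding result for an
unknown manifold, again with finitely many omissions. Feizmohammadi and
Krupchyk \cite{FK} asked how much can be recovered from a part of the spectrum,
and gave the first multidimensional result known to us with infinitely many
omissions. They recover a potential on a \emph{known} closed manifold. Their
omitted set contains $o(\sqrt\la)$ distinct eigenvalues below $\la$, and they
assume uniform observability of the eigenfunctions and a geometric condition on
the observation set. For an unknown manifold we know of no result which allows
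an infinite set of missing eigenvalues.

A second kind of incompleteness is the absence of norming constants. It occurs
in passive imaging and when sources and receivers are disjoint. Uniqueness was
proved under observability conditions in \cite{LO}, \cite{LNOY}, \cite{FKU}.
The weakest lower bound on the eigenfunctions that we know to suffice is due to
Ylinen \cite{Y}. On closed manifolds he requires the norm on the observation
set to be at least $c\exp(-C\la^\theta)$ with $\theta<1/2$, and he shows that
uniqueness fails for $\theta=1/2$.

Here we treat both kinds of incompleteness together. Let $(M,g)$ be a smooth
compact connected Riemannian manifold of dimension $n\ge2$, with smooth and
possibly empty boundary. Let $A=-\Delta_g$, with the Dirichlet or the Neumann
condition. Denote by $\la_1\le\la_2\le\dots$ its eigenvalues, by $\vp_j$ real
orthonormal eigenfunctions, and by $E_\la$ the kernel of $A-\la$. Let $\Gamma$
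be a non-empty open subset either of $\p M$ or of the interior $M\inte$. We put
$\B\vp=\p_\nu\vp|_\Gamma$ if $\Gamma\subset\p M$ and the Dirichlet condition is
imposed, and $\B\vp=\vp|_\Gamma$ in all other cases.

\begin{definition}
For $J\subset\mathbb N$, we call $(\Gamma,\{\la_j,\B\vp_j\}_{j\in J})$ the
spectral data of $(M,g)$ on $\Gamma$ with index set $J$.
\end{definition}

Let $(\wt M,\wt g)$ be a second manifold of dimension $n$, with the same type
of boundary condition and a set $\wt\Gamma$ of the same type as $\Gamma$. We
identify $\Gamma$ with $\wt\Gamma$ by a given diffeomorphism $\varkappa$.

\begin{definition}\label{equiv}
The spectral data of $M$ and $\wt M$ are almost equivalent if there are
subspaces $F_\la\subset E_\la$, $\wt F_\la\subset\wt E_\la$ and linear
bijections $W:F_\la\to\wt F_\la$ such that
\begin{enumerate}
\item $\wt\B W\vp=\B\vp$ for all $\vp\in F_\la$;
\item for every $\ve>0$, the $L^2$ operator norms of $W|_{F_\la}$ and of its
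inverse are at most $C_\ve e^{\ve\sqrt\la}$;
\item the number of omitted eigenfunctions,
$$m(\Lambda)=\sum_{\la\le\Lambda^2}
\big(\dim E_\la/F_\la+\dim\wt E_\la/\wt F_\la\big),$$
satisfies $\liminf_{\Lambda\to\infty}\Lambda^{-n}m(\Lambda)=0$.
\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
If the spectral data of $M$ and $\wt M$ are almost equivalent, there is an
isometry $\Psi:M\to\wt M$ with $\Psi|_\Gamma=\varkappa$. In particular, this is
so if the spectral data coincide on an index set $J$ with
\begin{equation}\label{dens}
\limsup_{N\to\infty}\frac{\#(J\cap[1,N])}{N}=1 .
\end{equation}
\end{theorem}

We add three comments.
\begin{enumerate}
\item To get the second assertion from the first, put $W\vp_j=\wt\vp_j$ for
$j\in J$. Conditions 1 and 2 are clear. If the $\limsup$ in (\ref{dens}) is
attained along $N_k$, take
$\Lambda_k^2=\frac12\min(\la_{N_k},\wt\la_{N_k})$. Then $m(\Lambda_k)=o(N_k)$,
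and $N_k\asymp\Lambda_k^n$ by Weyl's law.

\item One may omit any $o(\la^{n/2})$ of the eigenfunctions below $\la$. Since
only the upper density matters, the set $J$ may even have lower density zero.
For example, it can be the union of the intervals $[N_k,kN_k]$, where $N_k$
grows arbitrarily fast.

\item Condition 3 cannot be replaced by the assumption that half of the data
coincide, and condition 2 cannot be replaced by the same bound with one fixed
$\ve$; see section \ref{sharp}. We do not know whether a small positive
proportion of the data may be omitted.
\end{enumerate}

The scheme of the proof is taken from \cite{KiK}. There a localized wave is
carried from one manifold to the other through its Fourier coefficients. One
considers the maximal isometry that matches the eigenfunctions, and shows that
it cannot stop, since otherwise the wave would be reflected in only one of the
manifolds. The Gaussian beams of \cite{KiK} cannot be carried over in our
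setting, as some of their coefficients are unknown. We replace them by waves
which are orthogonal to the missing eigenfunctions up to a frequency $1/h$, but
whose own frequency is $o(1/h)$. Such waves exist by a count of dimensions. They
can be carried over with an error $e^{-1/h}$, and their low frequency makes this
error small enough for Tataru's estimate to give exact arrival times.

Section \ref{prelim} contains the notation and the Carleman estimate. In section
\ref{waves} we construct the waves and study their arrival times. Theorem
\ref{main} is proved in sections \ref{first} and \ref{global}. Section
\ref{further} gives applications, examples and open questions.

\section{Preliminary constructions}\label{prelim}

\subsection{Conventions}
Until the end of section \ref{global} we assume that the data are almost
equivalent. This assumption is symmetric, so every statement below also holds
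with $M$ and $\wt M$ interchanged. We write $F$ for the linear span of the
spaces $F_\la$, and extend $W$ to $F$ by linearity. The distances are denoted by
$d$ and $\wt d$. To speak of geodesics near the boundary, we embed both
manifolds in closed manifolds of dimension $n$. We fix $r_0>0$ smaller than a
quarter of the injectivity radii of the latter.

By condition 3 there is a sequence of numbers $h\to0$ with
\begin{equation}\label{mh}
m(1/h)=o(h^{-n}).
\end{equation}
The parameter $h$ always runs through this sequence. A quantity depending on $h$
is \emph{moderate} if it is $O(e^{\ve/h})$ for every $\ve>0$. It is
\emph{negligible} if it is $O(e^{-c/h})$ for some $c>0$.

\subsection{Smoothed waves}
Let $f=(f_h)$ be a family in $L^2(M)$ with moderate norm. For $a\ge1$ put
$$u^a(t)=u^a_h(t)=e^{-ahA}\cos(t\sqrt A)f_h .$$
These are smooth solutions of the wave equation which satisfy the boundary
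condition, and $\p_tu^a(0)=0$. By the spectral theorem and elliptic regularity,
they are moderate in $C^k(\R\times M)$ for every $k$. Let
$G_s(t)=(4\pi s)^{-1/2}e^{-t^2/4s}$. With convolution in $t$, we have
$u^a=G_{ah}*\cos(t\sqrt A)f_h$ and
\begin{equation}\label{semi}
u^{a+b}=G_{bh}*u^a,\qquad b>0 .
\end{equation}

\begin{lemma}\label{upgrade}
Let $u^a$ be negligible in $L^2(O)$, where $O\subset\R\times M$ is open. Then
$u^b$ is negligible in $C^k(K)$ for all $b\ge a$, all $k$ and all compact
$K\subset O$. The same holds for $\B u^a$ on open subsets of $\R\times\Gamma$.
\end{lemma}

\begin{proof}
For $b=a$, interpolate between the negligible $L^2$ norm and a moderate $C^N$
norm with $N$ large. For $b>a$, use (\ref{semi}). The integral of $G_{(b-a)h}$
over the complement of a fixed neighborhood of $0$ is negligible.
\end{proof}

\begin{definition}
A point of $\R\times M$ lies outside $Z(f)$ if, for some $a$, the function $u^a$
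is negligible in $L^2$ in a neighborhood of this point. We put
$$Z_0(f)=\{x:(0,x)\in Z(f)\},\qquad
\theta_f(x)=\inf\{|t|:(t,x)\in Z(f)\}.$$
\end{definition}

The set $Z(f)$ is closed, so the \emph{arrival time} $\theta_f$ is lower
semicontinuous. By Lemma \ref{upgrade}, on a compact set disjoint from $Z(f)$
the function $u^a$ is negligible with all derivatives, for every large $a$.

\subsection{Carleman estimate}
We use the following result of Tataru \cite{Tat}. It is a weakened form of the
statement given in \cite[section 2]{HLLO}; see also \cite[section 2.5]{KKL}.

\begin{theorem}\label{tataru}
Let $P=\p_t^2-\Delta_g$, where $g$ is a smooth metric on an open subset of
$\R^n$, independent of $t$. Let $\psi$ be smooth near $p\in\R^{1+n}$, with
$\psi(p)=0$ and $(\p_t\psi)^2\ne|\nabla_x\psi|_g^2$ at $p$. There are a real
quadratic polynomial $\phi$ with $\phi(p)=0$ and numbers $R,\kappa,\ve_0>0$ with
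the following properties. On $\{\psi\le0\}\cap\overline{B_R(p)}\setminus\{p\}$
we have $\phi<0$. For each $\ve\in(0,\ve_0)$, all large $\tau$, and all
$w\in H^2$ supported in $B_R(p)$,
\begin{equation}\label{carl}
\|G_{\ve/2\tau}*(e^{\tau\phi}w)\|_{L^2}\le
C\|e^{\tau\phi}Pw\|_{L^2}+Ce^{-\kappa\tau/\ve}\|e^{\tau\phi}w\|_{H^1}.
\end{equation}
\end{theorem}

\section{Waves which avoid the missing eigenfunctions}\label{waves}

\subsection{Unique continuation}
The next lemma is a qualitative relative of the low frequency estimates in
\cite{BKL}, \cite{LL}. Thanks to (\ref{semi}) it has a short proof.

\begin{lemma}\label{ucp}
Let $P$, $\psi$, $p$ be as in Theorem \ref{tataru}, with $p\in\R\times X$ for a
ball $X\subset\R^n$. Let the functions $v^a=v^a_h\in H^2_{\rm loc}(\R\times X)$,
$a\ge1$, be moderate in $C^1(\R\times X)$ and satisfy (\ref{semi}). Assume that,
for some neighborhood $O$ of $p$,
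\begin{description}
\item[(i)] $Pv^a$ is negligible in $L^2(O)$ for all large $a$;
\item[(ii)] if $K\subset O\cap\{\psi>0\}$ is compact, then $v^a$ is negligible
in $C^1(K)$ for all large $a$.
\end{description}
Then there are arbitrarily large $b$ such that $v^b$ is negligible in $L^2$ in a
neighborhood of $p$.
\end{lemma}

\begin{proof}
Decrease $R$ so that $\overline{B_R(p)}\subset O$, and let $L$ be the maximum of
$|\phi|$ on this ball. Take $\chi\in C_0^\infty(B_R(p))$ equal to $1$ on
$B_{R/2}(p)$. For some $c_0>0$, the compact set
$$K={\rm supp}\,d\chi\cap\{\phi\ge-c_0\}$$
lies in $\{\psi>0\}$. Fix a large $a$ and $c_1>0$ such that $\|Pv^a\|_{L^2(O)}$
and $\|v^a\|_{C^1(K)}$ are $O(e^{-c_1/h})$. Put $\tau=\alpha/h$, where
$\alpha=c_1/(L+c_0)$. Treating $K$ and the rest of ${\rm supp}\,d\chi$
separately, we get
$$\|e^{\tau\phi}P(\chi v^a)\|_{L^2}\le e^{-c_0\tau+o(\tau)} .$$
If $\ve<\kappa/(L+c_0)$, the last term in (\ref{carl}) with $w=\chi v^a$ obeys
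the same bound. Hence so does
$\|G_{\ve/2\tau}*(e^{\tau\phi}\chi v^a)\|_{L^2}$.

We now remove the cut-off. If $(t,x)\in B_{R/4}(p)$ and $\chi(s,x)\ne1$, then
$|t-s|\ge R/4$. As $\phi$ is quadratic, for small $\ve$ and all such points
$$\phi(s,x)-\frac{(t-s)^2}{2\ve}\le-c_0-(t-s)^2 .$$
Since $v^a$ is moderate uniformly in time, it follows that
\begin{equation}\label{nocut}
\|G_{\ve/2\tau}*(e^{\tau\phi}v^a)\|_{L^2(B_{R/4}(p))}\le e^{-c_0\tau+o(\tau)} .
\end{equation}

The left side can be computed. Given $(t^*,x)$, put
$t=t^*-\ve\p_t\phi(t^*,x)$. Completing the square in $s$ gives
$$\phi(s,x)-\frac{(t-s)^2}{2\ve}=\phi^*(t^*,x)-\frac{(s-t^*)^2}{2\ve'},$$
where $\phi^*=\phi-\frac\ve2(\p_t\phi)^2$ and $1/\ve'=1/\ve-\p_t^2\phi$. The
constant $\ve'$ is positive for small $\ve$. By (\ref{semi}),
$$\big(G_{\ve/2\tau}*(e^{\tau\phi}v^a)\big)(t,x)
=(\ve'/\ve)^{1/2}e^{\tau\phi^*(t^*,x)}\,v^{b}(t^*,x),
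\qquad b=a+\frac{\ve'}{2\alpha}.$$
Fix $\ve$ so small that, in addition, $\phi^*(p)>-c_0/2$ and the affine
bijection $(t^*,x)\mapsto(t,x)$ sends $p$ into $B_{R/4}(p)$. Both properties
persist in a neighborhood $O'$ of $p$. Then (\ref{nocut}) yields
$\|v^b\|_{L^2(O')}\le e^{-c_0\tau/2+o(\tau)}$, which is negligible.
\end{proof}

\begin{corollary}\label{trace}
A point $p\in\R\times\Gamma$ lies outside $Z(f)$ if and only if, for some $a$,
the trace $\B u^a$ is negligible in $L^2$ near $p$.
\end{corollary}

\begin{proof}
For $\Gamma\subset M\inte$ this is the definition. Let $\Gamma\subset\p M$. The
condition is necessary by Lemma \ref{upgrade}. For the converse, use boundary
normal coordinates $(x',x_n)$, with $x_n\ge0$ in $M$, and extend $g$ smoothly to
$x_n<0$. Put
$$e^a(t,x)=u^a(t,x',0)+x_n\p_nu^a(t,x',0).$$
One of the two traces on the right vanishes, and the other is $\pm\B u^a$. So
$e^a$ is negligible in $C^2$ near $p$ for all large $a$. Let $v^a=u^a-e^a$ for
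$x_n\ge0$, and $v^a=0$ for $x_n<0$. Then $v^a\in H^2_{\rm loc}$ satisfies
(\ref{semi}), and $Pv^a=-1_{\{x_n>0\}}Pe^a$. Lemma \ref{ucp} with $\psi=-x_n$
shows that $u^b=v^b+e^b$ is negligible near $p$ in $\R\times M$ for some $b$.
\end{proof}

\subsection{Arrival times}

\begin{lemma}\label{arrival}
For every moderate family $f$ and every $z\in M$,
\begin{equation}\label{arr}
d(z,Z_0(f))\le\theta_f(z)\le d(z,Z_0(f)\cap M\inte),
\end{equation}
where the distance to the empty set is $\infty$.
\end{lemma}

\begin{proof}
Let $T<d(z,Z_0(f))$. For large $a$, the function $u^a(0)$ is negligible in $H^1$
on the ball $B(z,T)$, and $\p_tu^a(0)=0$. By the local energy estimate, $u^a$ is
negligible in $L^2$ on the cone $\{|t|+d(x,z)<T\}$. Hence $\theta_f(z)\ge T$,
which proves the first inequality.

For the second, let $z\in M\inte$, $r<\min(r_0,d(z,\p M))$ and
$0<T<\theta_f(z)$. Take a smooth function $\sigma$ on $[0,r)$ with
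$\sigma(0)=0$, $\sigma'>1$ and $\sigma(s)\to\infty$ as $s\to r$. For $\delta>0$
consider
$$\Phi(t,x)=T-\sqrt{t^2+\delta^2}-\sigma(d(x,z))
\quad\hbox{on }\R\times B(z,r).$$
Suppose that $\Phi$ is positive somewhere on $Z(f)$. Then it attains its maximum
over $Z(f)$ at some point $p=(t,x)$. Here $|t|<T$, so $x\ne z$. Thus $\Phi$ is
smooth near $p$, and $|\p_t\Phi|<1<|\nabla_x\Phi|$. Lemma \ref{ucp}, with
$v^a=u^a$ and $\psi=\Phi-\Phi(p)$, gives $p\notin Z(f)$, a contradiction. So
$\Phi\le0$ on $Z(f)$.

Let $\delta\to0$, and let $\sigma$ tend pointwise to the identity. We obtain
$$\theta_f(z)\le\theta_f(x)+d(x,z),\qquad x\in B(z,r).$$
Applying this repeatedly along paths in $M\inte$, we get the same inequality for
all $x,z\in M\inte$. By lower semicontinuity it extends to $z\in\p M$. It
remains to take $x\in Z_0(f)\cap M\inte$, where $\theta_f(x)=0$.
\end{proof}

\subsection{Localized families}
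This is the only place where conditions 2 and 3 of Definition \ref{equiv} are
used.

\begin{lemma}\label{local}
Let $Y\subset M\inte$ be a closed ball with center $y$ and radius $\ve<r_0$.
There is a family $f_h\in F$ such that $f$ and $\wt f=Wf$ are moderate and
\begin{equation}\label{loc}
\emptyset\ne Z_0(f)\subset Y .
\end{equation}
Moreover, $|\theta_f(w)-d(w,y)|\le\ve$ for $w\in M$, and
$\theta_{\wt f}=\theta_f$ on $\Gamma$.
\end{lemma}

\begin{proof}
Put $m=m(1/h)$. Consider the span of the first $m+1$ Dirichlet eigenfunctions of
$Y$, extended by zero. It contains a function $f_h$ of norm one which is
orthogonal to $E_\la\ominus F_\la$ for all $\la\le h^{-2}$, since these are at
most $m$ linear conditions. By Weyl's law for $Y$ and (\ref{mh}),
$$\|A^{1/2}f_h\|^2=\|\nabla f_h\|^2\le C(m+1)^{2/n}=o(h^{-2}).$$
Jensen's inequality for the spectral measure of $f_h$ gives, for every $a$,
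$$\|u^a(0)\|^2=(e^{-2ahA}f_h,f_h)\ge e^{-2ah\|A^{1/2}f_h\|^2}=e^{-o(1/h)} .$$
So $u^a(0)$ is never negligible in $L^2(M)$, and $Z_0(f)\ne\emptyset$ by the
compactness of $M$. On the other hand, $\cos(t\sqrt A)f_h$ vanishes for
$|t|<d(x,Y)$. Its convolution with $G_{ah}$ is therefore negligible near each
point $(0,x)$ with $x\notin Y$. This proves (\ref{loc}).

Now replace $f_h$ by its projection onto the eigenspaces with $\la\le h^{-2}$.
This changes $u^a(t)$ by at most $e^{-1/h}$ in $L^2(M)$, so $Z(f)$ is unchanged.
The new $f_h$ belongs to $F$. Since different eigenspaces are orthogonal,
condition 2 gives $\|Wf_h\|\le C_\delta e^{\delta/h}$ for every $\delta>0$.

The estimate of $\theta_f$ follows from (\ref{loc}) and (\ref{arr}). Finally, the
waves generated by $f$ and $\wt f$ satisfy $\wt u^a=Wu^a$, so that
$\wt\B\wt u^a=\B u^a$. By Corollary \ref{trace}, the sets $Z(f)$ and $Z(\wt f)$
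coincide over $\Gamma$.
\end{proof}

\section{First isometry}\label{first}

\subsection{Comparison of distances}
As in \cite{KiK}, we work with isometries that respect the eigenfunctions.

\begin{definition}
A matching is a diffeomorphism $\Psi:V\to\wt V$ between open subsets of $M\inte$
and $\wt M\inte$ such that $\Psi^*\wt g=g$ and $(W\vp)\circ\Psi=\vp$ on $V$ for
all $\vp\in F$.
\end{definition}

If $\Psi$ is a matching and $f$ is a family from Lemma \ref{local}, then
$\wt u^a(t,\Psi(w))=u^a(t,w)$ on $\R\times V$. Hence
\begin{equation}\label{same}
\theta_{\wt f}\circ\Psi=\theta_f\quad\hbox{on }V .
\end{equation}
In the next lemma, $\Sigma$ is either $\Gamma$ or the domain of a matching
$\Psi$. For $w\in\Sigma$ we write $\wt w$ for $\varkappa(w)$ or $\Psi(w)$,
respectively.

\begin{lemma}\label{compare}
Let $y\in M\inte$ and $z\in\Sigma$. Assume that the closed ball in $\wt M$ with
center $\wt z$ and radius $d(z,y)$ contains no point of
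$\p\wt M\setminus\wt\Gamma$. Then there is $x\in\wt M$ such that
\begin{equation}\label{comp}
\wt d(\wt z,x)=d(z,y),\qquad
\wt d(\wt w,x)\ge d(w,y)\quad\hbox{for all }w\in\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
Take the family $f$ of Lemma \ref{local} with a small $\ve$. Then
$|\theta_{\wt f}(\wt w)-d(w,y)|\le\ve$ for $w\in\Sigma$. By the first inequality
in (\ref{arr}), there is $x_\ve\in Z_0(\wt f)$ with
$$\wt d(\wt z,x_\ve)\le d(z,y)+\ve .$$
Suppose that $x_\ve\in\p\wt M$. Since $\p\wt M\setminus\wt\Gamma$ is compact and
$\ve$ is small, $x_\ve$ lies in $\wt\Gamma$. Then $\Gamma\subset\p M$, and
$\theta_{\wt f}=\theta_f>0$ on $\Gamma$. This contradicts
$\theta_{\wt f}(x_\ve)=0$. So $x_\ve$ is an interior point, and the second
inequality in (\ref{arr}) gives
$$\wt d(\wt w,x_\ve)\ge\theta_{\wt f}(\wt w)\ge d(w,y)-\ve,\qquad w\in\Sigma .$$
Any limit point of $x_\ve$ as $\ve\to0$ satisfies (\ref{comp}).
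\end{proof}

\subsection{Isometry near $\Gamma$}

\begin{lemma}\label{start}
Every point of $\Gamma$ has a neighborhood in $M$ on which there is an isometry
into $\wt M$ that agrees with $\varkappa$ on $\Gamma$ and is a matching in the
interior.
\end{lemma}

\begin{proof}
Let first $\Gamma\subset M\inte$. Lemma \ref{compare} with $y=z$ gives
$\wt d(\wt w,\wt z)\ge d(w,z)$ for all $w,z\in\Gamma$. By symmetry equality
holds. So $\varkappa^*\wt g=g$, and $\varkappa$ is a matching by condition 1.

Let now $\Gamma\subset\p M$. Choose a connected neighborhood
$\Gamma_0\Subset\Gamma$ of the given point and a small $r<r_0$. We require that,
in both manifolds, the boundary normal coordinates $(z,s)$ be regular on
$\Gamma_0\times[0,r)$, with $s$ equal to the distance to the boundary. We also
require that the balls of radius $2r$ centered in $\Gamma_0$ meet the boundary
only in $\Gamma$. Let $\Theta$ send the point of $M$ with coordinates $(z,s)$ to
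the point of $\wt M$ with coordinates $(\wt z,s)$.

Let $y=(z,s)$ with $0<s<r$, and take $x$ from Lemma \ref{compare}. Then
$\wt d(\wt z,x)=s$, and $\wt d(\wt w,x)\ge s$ for all $w\in\Gamma$. Any boundary
point within distance $s$ of $x$ lies in $\wt\Gamma$. So $\wt z$ is a nearest
boundary point to $x$, that is, $x=\Theta(y)$. We have shown that
$\wt d(\wt w,\Theta(y))\ge d(w,y)$. The reverse inequality follows by symmetry,
and hence
\begin{equation}\label{dist}
\wt d(\wt w,\Theta(y))=d(w,y),\qquad w\in\Gamma .
\end{equation}

The short geodesic from $z$ to $y$ is transversal to the boundary. Therefore
both sides of (\ref{dist}) are smooth in $(w,y)$ for $w$ near $z$. Their common
differential with respect to $y$ has length one both for $g$ and for
$\Theta^*\wt g$. As $w$ runs through a neighborhood of $z$ in $\Gamma$, this
covector fills an open subset of the unit sphere. Two quadratic forms which
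agree on an open cone are equal, so $\Theta^*\wt g=g$.

For $\vp\in F_\la$, the functions $\vp$ and $(W\vp)\circ\Theta$ now satisfy the
same elliptic equation. They have the same Cauchy data on $\Gamma_0$, by
condition 1 and the boundary condition. By unique continuation they coincide.
\end{proof}

\section{Global isometry}\label{global}

\subsection{The maximal matching}

\begin{lemma}\label{extend}
Let $\Psi$ be a matching defined near $z$. Let $r\le r_0$, and let $2r$ be less
than both $d(z,\p M)$ and $\wt d(\Psi(z),\p\wt M)$. Then
$$\Theta=\exp_{\Psi(z)}\circ\,d\Psi_z\circ\exp_z^{-1}$$
is a matching between the balls of radius $r$ centered at $z$ and $\Psi(z)$.
\end{lemma}

\begin{proof}
Let $0<d(z,y)<r$, and take $x$ from Lemma \ref{compare}, with $\Sigma$ the
domain of $\Psi$. The function $w\mapsto\wt d(\Psi(w),x)-d(w,y)$ is smooth near
$z$. It is non-negative and vanishes at $z$, so its differential at $z$ is zero.
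Thus the geodesics from $z$ to $y$ and from $\Psi(z)$ to $x$ have equal lengths,
and $d\Psi_z$ maps the initial direction of the first to that of the second.
This means that $x=\Theta(y)$.

By symmetry we get $\wt d(\Psi(w),\Theta(y))=d(w,y)$ for $w\in\Sigma$.
Differentiating in $y$ as in Lemma \ref{start}, we find that $\Theta^*\wt g=g$.
Since $\Psi$ is an isometry, $\Theta=\Psi$ near $z$. Hence
$(W\vp)\circ\Theta=\vp$ near $z$ for $\vp\in F_\la$. By elliptic unique
continuation this holds in the whole ball.
\end{proof}

\begin{lemma}\label{unique}
Let $\Psi_1$, $\Psi_2$ be matchings defined near $y_1$, $y_2$. Then
$\Psi_1(y_1)=\Psi_2(y_2)$ if and only if $y_1=y_2$.
\end{lemma}

\begin{proof}
Let $\Psi_1(y_1)=\Psi_2(y_2)$. Take $f$ from Lemma \ref{local} with $y=y_1$. By
(\ref{same}), $\theta_f(y_2)=\theta_f(y_1)\le\ve$, so $d(y_1,y_2)\le2\ve$. As
$\ve$ is arbitrary, $y_1=y_2$. The converse is the same statement for the
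inverse maps.
\end{proof}

Consequently, the union of all matchings is itself a matching. We denote it by
$\Psi:V\to\wt V$. By Lemma \ref{start}, $V$ is not empty.

\subsection{Identification of the boundaries}
We show first that the functions in $F$ cannot all be reflected by an interior
hypersurface.

\begin{lemma}\label{wall}
There is no smooth hypersurface $S\subset M\inte$ on which every $\vp\in F$
satisfies the Dirichlet condition. The same holds for the Neumann condition.
\end{lemma}

\begin{proof}
Suppose that $S$ is such a hypersurface. Take $q\in S$ and $\rho>0$ so small
that $S$ divides the ball $B(q,4\rho)$ into two parts $D_\pm$. Let $f$ be the
family of Lemma \ref{local} for a closed ball $Y\subset D_+\cap B(q,\rho/2)$.
For large $a$, the function $u^a(0)$ is negligible in $H^1(D_-\cap B(q,3\rho))$.
Since $u^a(t)\in F$, no energy passes through $S$. The local energy estimate in
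$D_-$ shows that $u^a$ is negligible in $L^2$ on
$$\{(t,x):x\in D_-,\ |t|+d(x,q)<3\rho\}.$$
Hence $\theta_f\ge2\rho$ on $D_-\cap B(q,\rho/2)$. But on this set
$\theta_f\le\rho$, by (\ref{loc}) and (\ref{arr}). This is a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}} Suppose that $V\ne M\inte$. As
$M\inte$ is connected, there are points $y_k\in V$ converging to some
$y\in M\inte\setminus V$. Passing to a subsequence, we may assume that
$\Psi(y_k)\to x\in\wt M$. There are two cases.
\begin{enumerate}
\item $x\in\wt M\inte$. Then Lemma \ref{extend} applies at $y_k$ with a radius
independent of $k$. So $y\in V$, a contradiction.

\item $x\in\p\wt M$. Let $\delta<r_0$ be so small that $8\delta<d(y,\p M)$. Let
$O$ be the set of interior points of $\wt M$ at distance less than $\delta$ from
$x$. Fix a large $k$. Any point of $O$ can be joined to $\Psi(y_k)$ by a path in
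$\wt M\inte$ of length less than $3\delta$. As long as this path stays in
$\wt V$, its preimage stays in $B(y,4\delta)$. So Lemma \ref{extend} applies
along the path with a fixed radius, and the whole path lies in $\wt V$. Thus
$O\subset\wt V$ and $\Psi^{-1}(O)\subset B(y,4\delta)$.

Take a point $\wt q=\Psi(q)$ of $O$ on the inward normal at $x$, close to $x$.
By transversality, the short geodesics from $\wt q$ to the points of $O$ near $x$
lie in $O$. At these points, therefore,
\begin{equation}\label{exp}
\Psi^{-1}=\exp_q\circ\,(d\Psi_q)^{-1}\circ\exp_{\wt q}^{-1}.
\end{equation}
The right side is a diffeomorphism on a full neighborhood of $x$ in the ambient
closed manifold. Hence $\Psi^{-1}$ extends smoothly and isometrically to
$\p\wt M$ near $x$, and maps this part of the boundary onto a smooth
hypersurface $S\subset M\inte$. For $\vp\in F$ we have
$\vp\circ\Psi^{-1}=W\vp$, so $\vp$ satisfies on $S$ the boundary condition of
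$\wt A$. This contradicts Lemma \ref{wall}.
\end{enumerate}
Thus $V=M\inte$, and by symmetry $\wt V=\wt M\inte$. The isometry $\Psi$ extends
to the completions $M$ and $\wt M$. It is smooth up to the boundary by formula
(\ref{exp}). By Lemma \ref{start}, it equals $\varkappa$ on $\Gamma$.
\hfill$\Box$

\section{Further results and open problems}\label{further}

\subsection{A single passive measurement}
Let $f\in\bigcap_k\mathcal D(A^k)$. We call the pair $(M,f)$ \emph{rich} if
there is a set $J$ of natural density one such that, for $j\in J$, the
eigenvalue $\la_j$ is simple and
$$|(f,\vp_j)|\ge c_\ve e^{-\ve\sqrt{\la_j}}\quad\hbox{for every }\ve>0,$$
with constants $c_\ve>0$. For example, the spectrum is simple for a generic
metric \cite{Uh}. In that case the random function
$f=\sum_je^{-\la_j^{1/4}}\xi_j\vp_j$, with independent standard Gaussian
$\xi_j$, is almost surely rich by the Borel--Cantelli lemma.

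\begin{corollary}
Let $(M,f)$ and $(\wt M,\wt f)$ be rich, and let
$$\B\cos(t\sqrt A)f=\wt\B\cos(t\sqrt{\wt A})\wt f\quad\hbox{for all }t>0 .$$
Then there is an isometry $\Psi:M\to\wt M$ with $\Psi|_\Gamma=\varkappa$ and
$f=\wt f\circ\Psi$.
\end{corollary}

\begin{proof}
Let $P_\la$, $\wt P_\la$ be the spectral projections. Separating the
frequencies, we get $\B P_\la f=\wt\B\wt P_\la\wt f$ for all $\la$. By unique
continuation, $\B$ is injective on each eigenspace. Put
$\mathcal L=\{\la_j:j\in J\}$, and define $\wt{\mathcal L}$ likewise. For
$\la\in\mathcal L\cap\wt{\mathcal L}$ let $WP_\la f=\wt P_\la\wt f$, and for all
other $\la$ let $F_\la$ and $\wt F_\la$ be zero.

Condition 1 holds, and condition 2 follows from richness. Every
$\la\in\mathcal L\setminus\wt{\mathcal L}$ is an eigenvalue of $\wt A$ whose
index is not in $\wt J$, and symmetrically. Hence $m(\Lambda)=o(\Lambda^n)$, and
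Theorem \ref{main} gives $\Psi$. Finally,
$\B P_\la(f-\wt f\circ\Psi)=0$ for all $\la$, so $f=\wt f\circ\Psi$.
\end{proof}

Thus one wave, with unknown initial state, determines both the manifold and this
state within the class of rich pairs. No controllability is required.

\subsection{Disjoint sources and receivers}
Let $M$ and $\wt M$ be closed. Let $\mathcal S$ and $\mathcal R$ be non-empty
open subsets of $M$, identified isometrically with subsets of $\wt M$. We say
that the wave data coincide if every source in
$C_0^\infty((0,\infty)\times\mathcal S)$ produces the same wave on
$(0,\infty)\times\mathcal R$ in both manifolds. For an open set $U$, consider the
condition
\begin{equation}\label{obs}
\|\vp\|_{L^2(M)}\le C_\ve e^{\ve\sqrt\la}\|\vp\|_{L^2(U)}
\quad\hbox{for all }\ve>0,\ \la\ge0,\ \vp\in E_\la .
\end{equation}
The following corollary closes the gap between the exponents $\la^\theta$,
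$\theta<1/2$, and $\sqrt\la$ in \cite{Y}.

\begin{corollary}\label{disj}
Let the wave data coincide. Assume either that both manifolds satisfy
(\ref{obs}) with $U=\mathcal R$, or that $M$ satisfies (\ref{obs}) with
$U=\mathcal R$ and with $U=\mathcal S$. Then $M$ and $\wt M$ are isometric.
\end{corollary}

\begin{proof}
Separating the frequencies, we see that the kernels of $P_\la$ and $\wt P_\la$
agree on $\mathcal R\times\mathcal S$. Restriction to an open set is injective
on each eigenspace. So there is a unique bijection $W:E_\la\to\wt E_\la$ with
$W\vp=\vp$ on $\mathcal R$. For an orthonormal basis $\vp_i$ of $E_\la$, the
kernel of $\wt P_\la$ is $\sum_iW\vp_i\otimes(W^*)^{-1}\vp_i$. It follows that
$W^*\wt\vp=\wt\vp$ on $\mathcal S$ for $\wt\vp\in\wt E_\la$.

Now (\ref{obs}) for $M$ and $\mathcal R$ bounds $W^{-1}$. The same condition for
$\wt M$ and $\mathcal R$ bounds $W$, and for $M$ and $\mathcal S$ it bounds
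$W^*$. In both cases Theorem \ref{main} applies with $\Gamma=\mathcal R$ and
$m=0$.
\end{proof}

\subsection{Limits of the theorem}\label{sharp}
\begin{itemize}
\item \emph{Half of the data is not enough.} The flat tori
$\R^2/(2\mathbb Z\times2\mathbb Z)$ and $\R^2/(\mathbb Z\times4\mathbb Z)$ are
not isometric, and both are double covers of
$\R^2/(\mathbb Z\times2\mathbb Z)$. The normalized lifts of the eigenfunctions
of the latter agree on a small disc, and make up half of each spectrum. Products
with $[0,1]$ give an example with boundary data.

\item \emph{Condition 2 is sharp.} Every closed manifold satisfies (\ref{obs})
for some $\ve$, and \cite{Y} constructs non-isometric closed manifolds with the
same wave data. For them, the map $W$ from the proof of Corollary \ref{disj}
satisfies conditions 1 and 3, and satisfies condition 2 with one fixed $\ve$.

\item \emph{There is no analogue for potentials.} Consider $[0,1]\times N$, where
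$N$ is closed, with the Dirichlet condition and $\Gamma=\{0\}\times N$. Let
$$q(r)=-2\frac{d^2}{dr^2}\log\Big(1+\int_0^r\sin^2\pi s\,ds\Big).$$
The operators $-d^2/dr^2$ and $-d^2/dr^2+q$ have the same Dirichlet eigenvalues,
and the same norming constants except for the first one; see \cite{PT}. So the
spectral data of $-\Delta$ and $-\Delta+q$ on $\Gamma$ differ for only
$O(\la^{(n-1)/2})$ of the eigenfunctions below $\la$.
\end{itemize}

\subsection{Open problems}
\begin{description}
\item[(i)] Does Theorem \ref{main} remain true if the matched eigenfunctions
only have density greater than $1/2$? Our proof does not allow the omitted ones
to have any positive density, since the frequency of the family in Lemma
\ref{local} would then be comparable with $1/h$.

\item[(ii)] How many eigenfunctions may be omitted when a potential is also to be
recovered? By the last example, one cannot in general allow
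$O(\la^{(n-1)/2})$ omissions.

\item[(iii)] We have considered smooth metrics only. For the Riemannian
polyhedra of \cite{KiK}, one would have to continue the matching across the
interfaces without using the omitted eigenfunctions.
\end{description}

\end{document}
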